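\documentclass[11pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title{\textbf{Periodic solutions on every energy level of the resonant Klein-Gordon equation on $\mathbb{S}^3$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, near any given spherically symmetric normal mode, the completely resonant cubic Klein-Gordon equation on $\mathbb{S}^3$ has time periodic solutions on \emph{every} sufficiently small energy level, with period close to the linear one. In spite of the small divisors no energy is excluded, whereas the families known so far are defined on Cantor sets. Every such level contains uncountably many bounded periodic orbits, and almost every level contains infinitely many of class $C^\infty$. The gaps of the Cantor family are covered by secondary branches born at its resonances. We prove that these branches reach arbitrarily large energies and branch again indefinitely. In particular every positive energy level carries uncountably many periodic orbits.
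\end{abstract}

\tableofcontents

\section{Introduction}

The conformally invariant Klein-Gordon equation
\begin{equation}\label{KG}
-\partial_{tt}\phi+\Delta_{\mathbb{S}^3}\phi-\phi=\phi^3,\qquad \phi:\R\times\mathbb{S}^3\to\R,
\end{equation}
is a standard model for nonlinear waves in anti-de Sitter space-time (AdS), see \cite{BCE}. There, time periodic solutions are expected to organize the part of phase space which escapes the turbulent instability \cite{BR,MR}. The purpose of this paper is to prove that periodic solutions of \eqref{KG} exist on every level of the conserved energy
\begin{equation}\label{energy}
E=\int_{\mathbb{S}^3}\Big(\frac12(\partial_t\phi)^2+\frac12|\nabla\phi|^2+\frac12\phi^2+\frac14\phi^4\Big)d\mu ,
\end{equation}
where $d\mu$ is the normalized measure of $\mathbb{S}^3$.

For finite dimensional Hamiltonian systems this is the classical form of the existence theory. The Lyapunov centre theorem and its resonant extensions by Weinstein \cite{We73} and Moser \cite{Mo} give periodic orbits, with periods close to the linear ones, on every energy level near a nondegenerate minimum. For \eqref{KG} these theorems do not apply, because a solution of frequency $\omega$ has to deal with the small divisors $j^2-\omega^2\ell^2$, where $\ell$ and $j$ are integers.

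The known results remove the frequencies at which these divisors are too small. After the formal expansions of Chatzikaleas \cite{Ch}, small periodic solutions of \eqref{KG} were constructed by Chatzikaleas and Smulevici \cite{CS} and by Berti, Langella and Silimbani \cite{BLS} for a set of frequencies of measure zero. Silimbani \cite{Si} then obtained, near each normal mode, a Cantor family of asymptotically full measure. Each resonance opens a gap in this family, and nothing is asserted about the energies which fall in the gaps.

Numerical computations of Ficek and Maliborski \cite{FM1,FM2} indicate what happens near the resonances. The family issuing from a normal mode forms a ``trunk'', from which many ``branches'' depart, each one associated with a high Fourier mode. Recently the same authors gave a computer-assisted proof of the existence of three large solutions of \eqref{KG} with frequency $23/8$, see \cite{FM3}, by a method going back to Arioli and Koch \cite{AK}.

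We prove that infinitely many branches exist, that they reach any prescribed energy, and that each of them carries further branches. We then use this tree to fill all the gaps in the energy. To our knowledge this is the first theorem of Lyapunov-Weinstein type for a Hamiltonian PDE with small divisors in which no energy level is lost.

\subsection{Main Results}

We consider spherically symmetric functions, namely functions of the distance $x\in[0,\pi]$ from a pole of $\mathbb{S}^3$. For them $d\mu=\frac2\pi\sin^2x\,dx$, and
$$
\e_j(x):=\frac{\sin(jx)}{\sin x},\qquad (-\Delta_{\mathbb{S}^3}+1)\e_j=j^2\e_j,\qquad j\geq1,
$$
is an orthonormal basis (our $\e_j$ is the $\e_{j-1}$ of \cite{Si}). Throughout the paper we fix an integer $m\geq1$ and work near the normal mode $\cos(mt)\e_m(x)$. The function $\phi(t,x)=u(\omega t,x)$ solves \eqref{KG} if and only if
\begin{equation}\label{F}
F(z,u):=z\,\partial_{tt}u+(-\Delta_{\mathbb{S}^3}+1)u+u^3=0,\qquad z=\omega^2 .
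\end{equation}

\begin{definition}
A \emph{site} is an element of
$$
\cZ:=\{\nu=(\ell,j)\in\Z^2\,:\,\ell,j\geq1,\ \ell\text{ odd},\ j\equiv m\bmod 2\}.
$$
We set $|\nu|:=\max\{\ell,\frac{j}{2m}\}$ and $\be_\nu(t,x):=\cos(\ell t)\e_j(x)$. For $s\geq0$ we define
$$
X^s:=\Big\{u=\sum_{\nu\in\cZ}u_\nu\be_\nu\,:\,\|u\|_s:=\sum_{\nu\in\cZ}|\nu|^s|u_\nu|<\infty\Big\}.
$$
\end{definition}

Since $|\e_j|\leq j$, if $u\in X^1$ then $\phi(t,x)=u(\omega t,x)$ is continuous on $\R\times\mathbb{S}^3$ and belongs to $C(\R,H^1)\cap C^1(\R,L^2)$. If $u$ solves \eqref{F}, then $\phi$ is an orbit of the flow of \eqref{KG} in the energy space. Its energy, computed at $t=0$, is
\begin{equation}\label{cE}
\cE(u):=\frac12\sum_jj^2\Big(\sum_\ell u_{\ell,j}\Big)^2+\frac14\int u(0,x)^4d\mu ,
\end{equation}
which is a continuous polynomial on $X^1$. If $u\in X^s$ for all $s$, then $\phi$ is $C^\infty$.

\begin{theorem}[Every small energy]\label{main}
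For any $m\geq1$ there exist $E_0,C>0$ such that, for \emph{every} $E\in\,]0,E_0[$, equation \eqref{KG} has uncountably many periodic solutions $\phi(t,x)=u(\omega t,x)$, $u\in X^1$, with energy exactly $E$, with pairwise different minimal periods $2\pi/\omega$, and satisfying
\begin{equation}\label{expansion}
\Big|\omega-m-\frac{3E}{4m^2}\Big|\leq CE^2,\qquad
\Big\|u-\frac{\sqrt{2E}}{m}\cos(t)\,\e_m\Big\|_1\leq CE^{\frac32}.
\end{equation}
For almost every $E\in\,]0,E_0[$, infinitely many such solutions are $C^\infty$.
\end{theorem}

Theorem \ref{main} follows from the next result, which has no restriction on the energy.

\begin{theorem}[The tree of periodic solutions]\label{tree}
For any $m\geq1$ there is a set $\cT_m$ of $C^\infty$ solutions $(z,u)$ of \eqref{F}, containing a Cantor family which bifurcates from the $m$-th normal mode (Proposition \ref{trunk}), such that the following holds for every $(z_*,u_*)\in\cT_m$.
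\begin{enumerate}
\item Let $I\subset\,]0,\infty[$ be a compact interval. There exist sites $p_n=(\ell_n,j_n)$ with $\ell_n\to\infty$ and $j_n^2/\ell_n^2\to z_*$, curves $(z_n,u_n)\in C^1(I,\R\times X^1)$ and sets $G_n\subseteq I$ with $\sum_n|I\setminus G_n|<\infty$, such that $(z_n(\xi),u_n(\xi))\in\cT_m$ for all $\xi\in G_n$. As $n\to\infty$, in the $C^1$ topology on $I$,
$$
z_n\to z_*,\qquad u_n-u_*-\frac{\xi}{j_n}\be_{p_n}\to0\ \text{ in }X^1,\qquad \cE(u_n)\to\cE(u_*)+\frac{\xi^2}{2}.
$$
Moreover $\partial_\xi z_n=\frac{3\xi}{2j_n\ell_n^2}(1+o(1))$.
\item Let $0\leq s<1$ and $\epsilon>0$. For \emph{every} $E>\cE(u_*)$ there are uncountably many solutions $(z,u)\in\R\times X^1$ of \eqref{F}, with pairwise different $z$, such that
\begin{equation}\label{close}
\cE(u)=E,\qquad |z-z_*|\leq\epsilon,\qquad\|u-u_*\|_s\leq\epsilon,\qquad\|u-u_*\|_1\leq4\sqrt{E-\cE(u_*)} .
\end{equation}
For almost every $E>\cE(u_*)$, infinitely many such solutions belong to $\cT_m$.
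\end{enumerate}
\end{theorem}

Some comments are in order.
\begin{enumerate}
\item Since $\cT_m$ contains solutions of arbitrarily small energy, every level $E>0$, however large, carries uncountably many periodic orbits with minimal period as close to $2\pi/m$ as we like. This is a counterpart for \eqref{KG} of the theorems of Rabinowitz \cite{Ra1} and Weinstein \cite{We78} on convex energy surfaces.
\item The result is new also for smooth solutions. They exist for a set of energies of full measure, and not only of asymptotically full measure.
\item For even $m$ the solutions vanish on the equator $x=\pi/2$. They therefore solve the conformal cubic equation on $\mathrm{AdS}_4$ with Dirichlet condition at infinity. Odd values of $m$ correspond to the Neumann condition. For $m=1$, one orbit on each level is already given by the solutions independent of $x$.
\item Item 1 of Theorem \ref{tree} can be applied again at any point $(z_n(\xi),u_n(\xi))$ with $\xi\in G_n$. Thus there are branches of every generation. Along a branch the frequency is almost constant while the energy sweeps a prescribed interval.
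\item We do not prove that the solutions can be taken smooth for the exceptional null set of energies. We make no claim about prescribing the frequency, and the solutions are not asserted to form a continuous curve.
\end{enumerate}

Cantor sets of parameters are a common feature of the bifurcation theory of periodic solutions of wave equations. We mention Wayne \cite{Wa}, Craig and Wayne \cite{CW}, Bourgain \cite{Bo} and Bambusi \cite{Ba} for nonresonant equations, and \cite{BP,GMP,BB06} for the completely resonant string. The variational methods initiated by Rabinowitz \cite{Ra2} prescribe a period commensurable with the length of the string, and do not prescribe the energy.

\subsection{Ideas of the proof}

Let $(z_*,u_*)$ be a smooth solution of \eqref{F} and let $p=(\ell,j)$ be a large site. The wave $b\,\be_p$ has energy about $j^2b^2/2$, but the strength of its nonlinear interactions is only $jb^2$. Hence for $b=\xi/j$ it carries the fixed energy $\xi^2/2$, and yet it is an arbitrarily small perturbation. The norm which reflects this is the scale invariant one, $\|\cdot\|_{1/2}$. The $p$-th component of $F(z,u_*+b\,\be_p+\dots)=0$ is approximately
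$$
j^2-z\ell^2+M+\tfrac34jb^2=0,
$$
where $M$ is the mean value of $3u_*^2$. So a branch should start near $z_p=(j^2+M)/\ell^2$, exactly where a first Melnikov condition fails. Such values $z_p$ accumulate at $z_*$. The proof has three parts.

\begin{itemize}
\item \emph{Isolating one resonance} (Section \ref{sec.inv}). We choose $p$ as a best approximation of $z_*$, so that the lower sites remain nonresonant at $z_p$. An integrality argument does the same for the sites of size up to $T\ell$, where $T$ is a large constant. A Lyapunov-Schmidt decomposition then gives a branch of approximate solutions whose error is a high power of $1/\ell$ (Section \ref{sec.branch}).
\item \emph{Nash-Moser theory along a branch} (Section \ref{sec.NM}). On the branch $z$ varies only by $O(\ell^{-3})$, and the potential $3u^2$ varies too. We show that nevertheless all the small eigenvalues of the linearized operator move in the same direction. Hence exact solutions exist outside a set of $\xi$ of measure $O(\ell^{-9})$, and almost all of them have the properties needed to branch again.
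\item \emph{Filling the gaps} (Section \ref{sec.proofs}). Given $E$, we start from a solution of lower energy and move along a branch until most of the missing energy is recovered. Then we branch again, and so on. The sequence converges in $X^1$ to a solution of energy $E$.
\end{itemize}

The distinction between singular and non-singular sites is due to Craig and Wayne \cite{CW}. Measure estimates by monotonicity of eigenvalues are used for instance by Berti and Bolle \cite{BB13}. The nondegeneracy of one-mode solutions needed in Section \ref{sec.trunk} is a simple case of the computations in \cite{CS,Si}. Exciting one new high mode at each step recalls P\"oschel's construction of almost periodic solutions \cite{Po}, and recovering an energy defect by faster and faster oscillations recalls convex integration \cite{DS}. Here, however, every step produces an exact periodic solution.

\section{From approximate to exact solutions}\label{sec.NM}

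We fix
$$
\eta:=\tfrac1{100},\qquad A:=4000,\qquad T:=A/\eta,
$$
and a small constant $\rho=\rho(m)\in\,]0,\frac18]$, on which finitely many smallness conditions will be imposed. Constants which multiply a power of $\rho$ depend only on $m$. In holomorphic arguments the coefficients $u_\nu$ are allowed to be complex.

A \emph{weight} is a nondecreasing function $w:[0,\infty[\,\to[1,\infty[$ such that $w(r+r')\leq w(r)w(r')$. We set
$$
\|u\|_{s,w}:=\sum_\nu w(|\nu|)|\nu|^s|u_\nu|,\qquad \|u\|_w:=\|u\|_{\frac12,w},\qquad
[f]_w:=\sum_\ell\ell^{\frac12}\sup_j\,w(|(\ell,j)|)|f_{\ell,j}| ,
$$
and we omit $w$ when $w\equiv1$. Thus $\|u\|=\|u\|_{1/2}$, and $[u]_w\leq\|u\|_w$. We shall use the weights
\begin{equation}\label{wN}
w_N(r):=N^{A\min\{r/N,\,1\}} .
\end{equation}
For $N$ large, $w_N(r)\leq2r^A$ for all $r\geq1$, because $r^{-1}\log r$ decreases for $r\geq3$. Moreover $w_N(r)\to1$ as $N\to\infty$, for each fixed $r$.

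We write $\langle f,g\rangle:=\sum_\nu f_\nu g_\nu=\frac1\pi\int_0^{2\pi}\!\int fg\,d\mu\,dt$, with associated norm $\|\cdot\|_{L^2}$, and
$$
\|\psi\|_*^2:=\sum_\ell\Big(\sum_j|\psi_{\ell,j}|\Big)^2,\qquad [f]_*^2:=\sum_\ell\sup_j|f_{\ell,j}|^2 .
$$
Then $|\langle f,\psi\rangle|\leq[f]_*\|\psi\|_*$, $[f]_*\leq\|f\|_{L^2}\leq\|f\|_*\leq\|f\|$ and $[f]_*\leq[f]$.

Let $P_N$ be the projector on the finite dimensional space $X_N:=\operatorname{span}\{\be_\nu:|\nu|\leq N\}$, and $P_N^\perp:=1-P_N$. We have $F(z,u)=D(z)u+u^3$, where $D(z)$ is diagonal with entries $D_\nu(z):=j^2-z\ell^2$. We set
$$
L(z,u):=D(z)+3u^2,\qquad L_N:=P_NL|_{X_N},\qquad M(u):=\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}3u^2\,dx\,dt .
$$
For real $(z,u)$ the operator $L_N$ is symmetric. A site is \emph{singular} for $z$ if $|D_\nu(z)|<1$.

\begin{definition}[Admissible solutions]\label{adm}
A real solution $(z,u)$ of \eqref{F} is \emph{admissible} if $u\in X^s$ for all $s$,
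\begin{equation}\label{small}
|z-m^2|<\rho,\qquad 0<\|u\|<\rho,
\end{equation}
and the following conditions hold.
\begin{itemize}
\item[(A1)] For each site $\nu$ and each $\epsilon>0$ there is $k\in\bigcup_NX_N$ with $[L(z,u)k-\be_\nu]<\epsilon$.
\item[(A2)] There is $\gamma>0$ such that $\dist(q\sqrt z,\Z)\geq\gamma q^{-1-\eta}$ for all integers $q\geq1$.
\item[(A3)] $|D_\nu(z)+M(u)|\geq\ell^{-\eta}$ for all but finitely many sites $\nu=(\ell,j)$.
\end{itemize}
We define $\cT_m$ as the set of admissible solutions.
\end{definition}

Let $I\subset\R$ be a compact interval and $U\subset\C$ an open neighbourhood of $I$. A prime denotes the derivative with respect to $\xi\in U$.

\begin{definition}[Seeds]\label{seed}
A \emph{seed of size $N$} is a holomorphic map $(z,u):U\to\C\times X_N$, real for real $\xi$, with the following properties.
\begin{itemize}
\item[(S1)] On $U$ we have $|z-m^2|\leq2\rho$, $\|u\|_{w_N}\leq2\rho$ and $P_NF(z,u)=0$.
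\item[(S2)] On $I$ we have $z'\geq N^{-4}$. Moreover $L_N(z,u)$ is invertible and $\|L_N^{-1}f\|_w\leq N^4[f]_w$ for both $w=1$ and $w=w_N$.
\item[(S3)] For $\xi\in I$ let $\Pi$ be the projector on the sites with $\ell>N/2$ and $|j-\ell\sqrt{z(\xi)}|\leq N^{-1/2}$. Then
$$
6|\langle uu'\psi,\psi\rangle|\leq\tfrac1{10}z'N^2\qquad\text{whenever}\quad\|\psi\|_*\leq2,\quad\|\psi-\Pi\psi\|_*\leq N^{-\frac13}.
$$
\end{itemize}
\end{definition}

The aim of this section is to prove the following result.

\begin{theorem}\label{NM}
Let $(z,u)$ be a seed of size $N\geq N_*(m,I,U)$. There exist $\tilde u\in C^1(I,X^1)$ and a measurable set $G\subseteq I$ with
$$
\sup_I\big(\|\tilde u-u\|_1+\|\tilde u'-u'\|_1\big)\leq N^{-100},\qquad|I\setminus G|\leq N^{-9},
$$
such that, for every $\xi\in G$, the pair $(z(\xi),\tilde u(\xi))$ is an admissible solution provided it satisfies \eqref{small}.
\end{theorem}

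\subsection{Fundamental Properties}

\begin{lemma}[Product estimates]\label{product}
There is $C=C(m)$ such that, for any weight $w$,
\begin{align}
[u_1u_2u_3]_w&\leq C\|u_1\|_w\|u_2\|_w\|u_3\|_w,\label{p1}\\
[u_1u_2^2]_w&\leq C\|u_1\|_{1,w}\|u_2\|_{0,w}\|u_2\|_w,\label{p2}\\
[u_1u_2\psi]_*&\leq C\min\big\{\|u_1\|\|u_2\|,\ \|u_1\|_1\|u_2\|_0\big\}\|\psi\|_* .\label{p3}
\end{align}
Furthermore $[\be_{\ell,j}^2\psi]_*\leq j\|\psi\|_*$ and $|M(u)|\leq6m\|u\|^2$.
\end{lemma}

\begin{proof}
We have $\e_j\e_k=\sum_{i=1}^{\min\{j,k\}}\e_{|j-k|+2i-1}$. Hence the symmetric coefficients $c(j_1,\dots,j_4):=\int\e_{j_1}\e_{j_2}\e_{j_3}\e_{j_4}d\mu$ vanish when $\sum j_i$ is odd, and satisfy
\begin{equation}\label{coeff}
0\leq c\leq\min_ij_i,\qquad c=0\ \text{ if }j_4\geq j_1+j_2+j_3,\qquad c(j,j,k,k)=\min\{j,k\}.
\end{equation}
The product $\be_{\nu_1}\be_{\nu_2}\be_{\nu_3}$ contains only the time frequencies $|\ell_1\pm\ell_2\pm\ell_3|$. It is therefore supported on sites of $\cZ$ with $|\nu|\leq|\nu_1|+|\nu_2|+|\nu_3|$, and
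\begin{equation}\label{basis}
[\be_{\nu_1}\be_{\nu_2}\be_{\nu_3}]\leq C\max_i|\nu_i|^{\frac12}\,\min_i|\nu_i| .
\end{equation}
The right hand side is bounded by $C\prod_i|\nu_i|^{1/2}$, and also by $C|\nu_1|(|\nu_2|^{1/2}+|\nu_3|^{1/2})$. This gives \eqref{p1} and \eqref{p2}.

In the basis $\cos(\ell t)$, the multiplication by $\cos(\ell_1t)\cos(\ell_2t)$ has nonnegative entries and operator norm at most $1$. By \eqref{coeff} it follows that $[\be_{\nu_1}\be_{\nu_2}\psi]_*\leq\min\{j_1,j_2\}\|\psi\|_*$, which implies \eqref{p3} and the bound for $\be_{\ell,j}^2\psi$. Finally the mean of $\e_j$ with respect to $dx$ is $0$ or $1$, so that of $\e_j\e_k$ lies between $0$ and $\min\{j,k\}\leq\sqrt{jk}$. This gives the bound on $M$.
\end{proof}

In particular, for $\rho$ small, every admissible solution satisfies
\begin{equation}\label{Msmall}
0<M(u)\leq\frac1{4T}.
\end{equation}

\begin{lemma}[Non-singular sites]\label{nonsing}
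Let $z=\omega^2$ with $\omega>0$ and $|z-m^2|\leq2\rho$. For each $\ell$ there is at most one site $\nu=(\ell,j)$ with $|j-\omega\ell|<1$. It satisfies $|\nu|=\ell$, and all singular sites are of this type. Moreover
\begin{equation}\label{sumD}
\sum_{j\,:\,|j-\omega\ell|\geq1}\frac{|(\ell,j)|^{\frac12}}{|D_{\ell,j}(z)|}\leq C(m).
\end{equation}
If $f$ is supported on non-singular sites, then $\|D^{-1}f\|_*\leq C[f]_*$ and $\|D^{-1}f\|_w\leq C[f]_w$ for any positive function $w$.
\end{lemma}

\begin{proof}
The first claims hold because the parity of $j$ is fixed, $\omega\leq m+\frac18$, and $|D_\nu|=|j-\omega\ell|(j+\omega\ell)$. Since $j+\omega\ell$ is comparable to $|\nu|$ and larger than $|j-\omega\ell|$, the terms in \eqref{sumD} are bounded by $C|j-\omega\ell|^{-3/2}$. The last claim follows from \eqref{sumD}, using $|D_\nu|\geq1$ and $|\nu|=\ell$ for the remaining site.
\end{proof}

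The next lemma plays the role of the smoothing estimates in the usual Nash-Moser schemes.

\begin{lemma}[Decay across a shell]\label{shell}
Let $K$ be large. Let $z_0\in\R$, $|z_0-m^2|\leq2\rho$, be such that no site with $K-K^{1/2}<|\nu|\leq K$ is singular for $z_0$. Assume that $|z-z_0|\leq K^{-3}$, $\|u\|\leq3\rho$ and $\|P^\perp_{K^{1/4}}u\|\leq K^{-10}$. If $h\in X_K$ and $L_K(z,u)h\in X_{K-K^{1/2}}$, then
$$
[P_K^\perp(3u^2h)]\leq CK^{-10}\|h\| .
$$
\end{lemma}

\begin{proof}
Let $g(r)$ equal $1$ for $r\leq K-K^{1/2}$ and $K^{10}$ for $r\geq K$, with $\log g$ affine in between. For $K$ large, $g(r+2K^{1/4})\leq2g(r)$. We split $u=P_{K^{1/4}}u+P^\perp_{K^{1/4}}u$. For the term of $3u^2h$ containing only the first part we use \eqref{basis} and the support property preceding it. For the other terms we use $g\leq K^{10}$. We obtain
$$
[3u^2h]_g\leq C\rho^2\|h\|_g+C\|h\| .
$$
On the shell we have $D(z)h=-3u^2h$ and $|D_\nu(z)|\geq\frac12|D_\nu(z_0)|$. Thus $\|h\|_g\leq\|h\|+C[3u^2h]_g$ by Lemma \ref{nonsing}. For $\rho$ small these two inequalities give $[3u^2h]_g\leq C\|h\|$. The lemma follows because $g=K^{10}$ on the range of $P_K^\perp$.
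\end{proof}

\begin{lemma}[Monotonicity]\label{mono}
Let $(z,u)$ be a seed of large size $N$. Let $\xi\in I$, $K\geq N$, and let $\psi\in X_K$ be real, with $\|\psi\|_{L^2}=1$ and $\|L_K(z,u)\psi\|_{L^2}\leq N^{-10}$. Then
$$
\big\langle\big(\partial_\xi L(z,u)\big)\psi,\psi\big\rangle\leq-N^{-3}.
$$
\end{lemma}

\begin{proof}
By \eqref{p3}, $[D\psi]_*\leq N^{-10}+C\rho^2\|\psi\|_*$. By Lemma \ref{nonsing}, $\|\psi\|_*\leq1+C[D\psi]_*$, since there is at most one singular site for each $\ell$. Hence $\|\psi\|_*\leq2$ and $[D\psi]_*\leq1$.

Let $|\nu|\leq N/2$ and $k:=L_N^{-1}\be_\nu$. By (S2), $\|k\|\leq N^5$ and $\|k\|_{w_N}\leq N^{5+A/2}$. We have $Lk=\be_\nu+P_N^\perp(3u^2k)$, and by \eqref{p1}
$$
[P_N^\perp(3u^2k)]\leq N^{-A}[3u^2k]_{w_N}\leq N^{5-A/2}.
$$
Since $\langle Lk,\psi\rangle=\langle k,L_K\psi\rangle$, we get $|\psi_\nu|\leq2N^{-5}$. There are $O(N^2)$ such sites, so $\|P_{N/2}\psi\|_*\leq CN^{-3}$.

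On the sites with $|\nu|>N/2$ and $|j-\ell\sqrt z|>N^{-1/2}$ we have $\sum_j|D_{\ell,j}|^{-1}\leq CN^{-1/2}$ for each $\ell$. This follows from \eqref{sumD} and, for the site with $|j-\ell\sqrt z|<1$, from $|D_\nu|\geq cN^{1/2}$. Together with $[D\psi]_*\leq1$ this proves that $\|\psi-\Pi\psi\|_*\leq CN^{-1/2}\leq N^{-1/3}$. In particular $\sum\ell^2\psi_{\ell,j}^2\geq N^2/5$. By (S3) and (S2),
$$
\langle(\partial_\xi L)\psi,\psi\rangle=-z'\sum\ell^2\psi_{\ell,j}^2+6\langle uu'\psi,\psi\rangle\leq-\tfrac1{10}z'N^2\leq-N^{-3}.\qedhere
$$
\end{proof}

\subsection{Nash-Moser Scheme}

We now prove Theorem \ref{NM}. Let
$$
K_n:=4^nN^{40},\qquad r_n:=K_n^{-10},\qquad\epsilon_0:=N^{-A}=K_0^{-100},\qquad\epsilon_{n+1}:=\epsilon_n/K_{n+1}.
$$
For $N$ large we have $\epsilon_n\leq K_n^{-100}$. Moreover $\epsilon_n$ decays faster than any power of $K_n$.

\smallskip\noindent
\emph{Step 1: the iteration.} We construct closed sets $I=G_0\supseteq G_1\supseteq\dots$ and maps $u_n=u+h_1+\dots+h_n$. The map $h_n$ takes values in $X_{K_n}$, is holomorphic on the complex $r_n$-neighbourhood $U_n$ of $G_n$, and is real for real $\xi$. On $U_n$ we require
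\begin{equation}\label{ind}
[F(z,u_n)]\leq\epsilon_n,\qquad\|h_n\|\leq K_n^8\epsilon_n\leq K_n^{-92}.
\end{equation}
For $n=0$ we take $u_0=u$. Then $F(z,u)=P_N^\perp u^3$, and the first bound follows from (S1), \eqref{wN} and \eqref{p1}.

Assume that the construction has been carried out up to step $n$. By Cauchy estimates, $\|h_i'\|\leq2K_i^{-82}$ within distance $r_i/2$ of $G_i$. Let $0\leq\theta_i\leq1$ be a smooth function on $\R$, equal to $1$ on $G_i$ and supported within distance $r_i/2$ of $G_i$, with $|\theta_i'|\leq C/r_i$. Then $\tilde u_n:=u+\sum_{i\leq n}\theta_ih_i$ is $C^1$ on $I$, equals $u_n$ on $G_n$, and
\begin{equation}\label{whit}
\sup_I\big(\|\tilde u_n-u\|_1+\|\tilde u_n'-u'\|_1\big)\leq C\sum_{i\geq1}K_i^{-81}\leq N^{-100}.
\end{equation}
Write $K:=K_{n+1}$. We define $G_{n+1}$ as the set of $\xi\in G_n$ such that
\begin{itemize}
\item[(i)] no site with $K-K^{1/2}<|\nu|\leq K$ is singular for $z(\xi)$;
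\item[(ii)] all the eigenvalues of $L_K(z(\xi),\tilde u_n(\xi))$ have modulus at least $K^{-4}$.
\end{itemize}
On $X_K$ we have $\|f\|_{L^2}\leq CK^{1/2}[f]$ and $\|h\|\leq CK^{3/2}\|h\|_{L^2}$. So (ii) gives $\|L_K^{-1}f\|\leq CK^6[f]$ on $G_{n+1}$. On $U_{n+1}$ we have $\|u_n\|\leq3\rho$ and $|z'|+\|u_n'\|\leq C$. Hence there $L_K(z,u_n)$ differs from its value at a point of $G_{n+1}$ by an operator of norm $O(K^{-8})$ from $\|\cdot\|$ to $[\,\cdot\,]$. By Neumann series,
\begin{equation}\label{invK}
\|L_K(z,u_n)^{-1}f\|\leq K^7[f]\qquad\text{on }U_{n+1}.
\end{equation}
Since $F(z,u_n)\in X_{3K/4}$, we can define $h=h_{n+1}:=-L_K(z,u_n)^{-1}F(z,u_n)$. Then $\|h\|\leq K^7\epsilon_n=K^8\epsilon_{n+1}$ and
$$
F(z,u_n+h)=P_K^\perp(3u_n^2h)+3u_nh^2+h^3 .
$$
As $u\in X_N$ and $N\leq K^{1/4}$, the bounds \eqref{ind} imply $\|P^\perp_{K^{1/4}}u_n\|\leq2K^{-23}$. So Lemma \ref{shell} applies, and
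$$
[F(z,u_n+h)]\leq CK^{-3}\epsilon_n+CK^{14}\epsilon_n^2\leq\epsilon_{n+1}.
$$

\smallskip\noindent
\emph{Step 2: measure estimates.} By Lemma \ref{nonsing}, condition (i) concerns at most $CK^{3/2}$ sites, all with $\ell\geq K/2$. Since $z'\geq N^{-4}$, each of them is singular for a set of $\xi$ of measure at most $8N^4K^{-2}$. Thus (i) fails on a set of measure at most $CN^4K^{-1/2}\leq K^{-1/4}$.

Let $\lambda(\xi)$ be the $k$-th eigenvalue, in increasing order, of the $C^1$ family of symmetric matrices $L_K(z(\xi),\tilde u_n(\xi))$, $\xi\in I$. The function $\lambda$ is Lipschitz. Wherever it is differentiable, $\lambda'=\langle(\partial_\xi L_K)\psi,\psi\rangle$ for some unit eigenvector $\psi$, see \cite[Chapter II, \S5]{Ka}. We have $\|\cdot\|_{L^\infty}\leq2m\|\cdot\|_1$ and $\|u\|_1+\|u'\|_1\leq CN^{1/2}$. By \eqref{whit}, the multiplication by $3(\tilde u_n^2-u^2)$ and its $\xi$-derivative therefore have norm at most $N^{-99}$ on $L^2$. Lemma \ref{mono} then shows that
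$$
\lambda'\leq-N^{-4}\qquad\text{almost everywhere on }\{|\lambda|<N^{-11}\}.
$$
Consequently $\lambda$ crosses the band $]-K^{-4},K^{-4}[$ at most once, and stays in it for a set of $\xi$ of measure at most $2N^4K^{-4}$. There are $O(K^2)$ eigenvalues, so (ii) fails on a set of measure at most $K^{-1}$. Summing over $n$, the set $G_\infty:=\bigcap_nG_n$ satisfies $|I\setminus G_\infty|\leq CN^{-10}\leq N^{-9}$.

\smallskip\noindent
\emph{Step 3: conclusion.} The maps $\tilde u_n$ converge in $C^1(I,X^1)$ to a map $\tilde u$ which satisfies the bound \eqref{whit}. Let $\xi\in G_\infty$. By \eqref{ind}, $F(z,\tilde u)=0$ and $\tilde u\in X^s$ for all $s$. Given a site $\nu$, take $n$ large, $K=K_{n+1}$ and $k:=L_K(z,u_n)^{-1}\be_\nu$. By Lemma \ref{shell}, \eqref{ind} and \eqref{invK},
$$
[L(z,\tilde u)k-\be_\nu]\leq[P_K^\perp(3u_n^2k)]+3[(\tilde u^2-u_n^2)k]\leq CK^{-3}[\be_\nu].
$$
This proves (A1). Since $z'>0$, (A2) holds for almost every $\xi$. Finally $M(\tilde u(\xi))$ is $C^1$. Hence, for large $\ell$, the derivative of $D_{\ell,j}(z)+M(\tilde u)$ is at most $-\ell^2z'/2$. The inequality in (A3) thus fails on a set of measure $O(\ell^{-2-\eta})$, which is empty except for $O(\ell)$ values of $j$. By the Borel-Cantelli lemma (A3) holds almost everywhere. Removing these two null sets from $G_\infty$ we obtain $G$. Theorem \ref{NM} is proved.\qed

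\section{Construction of the trunk}\label{sec.trunk}

The existence of a Cantor family near each normal mode is the result of \cite{Si}. We derive it again from Theorem \ref{NM}, because we need to know that its solutions are admissible.

\begin{proposition}\label{trunk}
For $\delta>0$ small there exist a curve $(z,u)\in C^1([1,2],\R\times X^1)$ and a set $G\subseteq[1,2]$ with $|[1,2]\setminus G|\leq\delta^9$, such that $(z(\xi),u(\xi))\in\cT_m$ for $\xi\in G$ and, in the $C^1$ norm,
\begin{equation}\label{trunkexp}
z=m^2+\tfrac34m\,\delta^2\xi^2+O(\delta^4),\qquad u=\delta\xi\,\be_{1,m}+O(\delta^3).
\end{equation}
\end{proposition}

\begin{proof}
We construct a seed of size $N:=1/\delta$ on $U:=\{|\xi-\frac32|<1\}$. Let $a:=\delta\xi$ and $\be:=\be_{1,m}$. We split the sites with $|\nu|\leq N$ into the resonant set $V:=\{j=m\ell\}$ and its complement $R$. We look for
$$
z=m^2+a^2\zeta,\qquad u=a(\be+k),\qquad k=k_V+k_R\in X_N,\quad k_{1,m}=0 .
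$$
By \eqref{coeff}, the projection of $\be^3$ on $V$ is $\frac34m\,\be$. Also, the multiplication by $3\be^2$, compressed to $V$, is diagonal. Its entry is $\frac94m$ for $\ell=1$ and $\frac32m$ for $\ell\geq3$. Hence $P_NF(z,u)=0$ is equivalent to $\zeta=((\be+k)^3)_{1,m}=\frac34m+O(\|k\|)$ together with
$$
k_\nu=\frac{(3\be^2k_R+3\be k^2+k^3)_\nu}{\zeta\ell^2-\frac32m}\quad(\nu\in V,\ \ell\geq3),\qquad
k_\nu=-a^2\frac{((\be+k)^3)_\nu}{D_\nu(z)}\quad(\nu\in R).
$$
For small $k$ the first denominator has modulus at least $m\ell^2/2$. On $R$ we have $|D_\nu(m^2)|\geq\ell$, and so $|D_\nu(z)-D_\nu(m^2)|\leq C\delta|D_\nu(m^2)|$. We use \eqref{p1} and Lemma \ref{nonsing} with the weight $w(r)=\exp(r)$. For $C_1$ large and $\delta$ small, the right hand sides define a contraction of a ball of radius $O(\delta^2)$ for the norm $\|k_V\|_w+C_1\|k_R\|_w$. The fixed point is holomorphic in $\xi\in U$ and real for real $\xi$. Since $w_N\leq w$, (S1) holds. Cauchy estimates give \eqref{trunkexp}, and in particular $z'\geq m\delta^2$ on $[1,2]$.

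Consider now $L_N(z,u)$ as an operator from $\|\cdot\|_w$ to $[\,\cdot\,]_w$, with $w=1$ or $w=w_N$. Its block on $R$ has bounded inverse, and its off-diagonal blocks are $O(\delta^2)$. On $V$, where the two norms coincide, the Schur complement is $a^2(B+O(\delta^2))$. Here $B$ is diagonal, with entries $\frac94m-\zeta$ for $\ell=1$ and $\frac32m-\zeta\ell^2$ for $\ell\geq3$, all of modulus at least $1$. Thus $L_N^{-1}=O(N^2)$, and (S2) holds. By \eqref{p3} the left hand side in (S3) is $O(\delta^2)$, while $z'N^2\geq m$. So $(z,u)$ is a seed, and Theorem \ref{NM} concludes the proof.
\end{proof}

\section{Construction of the branches}\label{sec.branch}

In this section and in the next one we fix $(z_*,u_*)\in\cT_m$, and we write $\omega_*:=\sqrt{z_*}$, $W:=3u_*^2$ and $M:=M(u_*)$. We also fix a compact interval $I\subset\,]0,\infty[$ and a bounded complex neighbourhood $U$ of $I$ with $0\notin\overline U$. From now on $p=(\ell,j)$ denotes the site to be excited, and a generic site is written $\nu=(\ell_\nu,j_\nu)$. We set
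$$
z_p:=\frac{j^2+M}{\ell^2},\qquad N:=T\ell,\qquad\mathcal L:=L(z_p,u_*),
$$
and we let $Q$ be the projector on the sites $\nu\neq p$ with $|\nu|\leq N$. The implicit constants in $\lesssim$ and $O(\cdot)$ may depend on $z_*,u_*,I,U$, but not on $p$. The symbol $O(\ell^{-\infty})$ means $O(\ell^{-n})$ for all $n$. By the properties of $w_N$ and dominated convergence,
\begin{equation}\label{domconv}
\|u_*\|_{s,w_N}\to\|u_*\|_s\ \text{ for all }s,\qquad\|P_N^\perp u_*\|_{1,w_N}=O(\ell^{-\infty}).
\end{equation}
The key ingredient is the following proposition, whose proof is postponed to Section \ref{sec.inv}.

\begin{proposition}[Invertibility of the linearized operator]\label{inverse}
There are sites $p=(\ell,j)$ with arbitrarily large $\ell$ such that, for both $w=1$ and $w=w_N$:
\begin{enumerate}
\item $|z_p-z_*|\leq\ell^{-2+\eta}$;
\item $Q\mathcal LQ$ is invertible on $QX_N$, and $\|(Q\mathcal LQ)^{-1}f\|_w\lesssim\ell^\eta[f]_w$;
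\item there is a real $\chi\in QX_N$, supported on sites with $|\ell_\nu-\ell|\leq\ell^{1/4}$, such that
$$
\|\chi\|_w\lesssim\ell^{-1}\|\be_p\|_w,\qquad[\mathcal L\be_p+D(z_p)\chi]_w=O(\ell^{-\infty}).
$$
\end{enumerate}
\end{proposition}

Let $p$ be such a site, with $\ell$ large. Then $j/\ell$ is close to $\omega_*$, $|p|=\ell$, and $w_N(|p|)=N^\eta\lesssim\ell^\eta$. We look for a solution of $P_NF(z,u)=0$ of the form
\begin{equation}\label{ansatz}
z=z_p+\frac{\zeta}{\ell^2},\qquad u=P_Nu_*+y,\qquad y=b\,\tilde\be+h,\qquad b:=\frac\xi j,\qquad\tilde\be:=\be_p+\chi,
\end{equation}
where $\xi\in U$, $|\zeta|\leq\ell^{-3/4}$ and $h\in QX_N$. By item 3, $\mathcal L\tilde\be=W\chi+O(\ell^{-\infty})$. Therefore
\begin{equation}\label{sizes}
\|b\tilde\be\|\lesssim\ell^{-\frac12},\qquad\|b\tilde\be\|_0\lesssim\ell^{-1},\qquad\|b\chi\|+[b\mathcal L\tilde\be]\lesssim\ell^{-\frac32},
\end{equation}
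and the same bounds hold with the weight $w_N$, up to a factor $\ell^\eta$. Let $\Lambda$ be the diagonal operator with entries $(\ell_\nu/\ell)^2$, which is bounded by $T^2$ on $X_N$. Then
\begin{equation}\label{expand}
F(z,u)=\mathcal Ly-\zeta\Lambda y+3u_*y^2+y^3+\mathcal R,
\end{equation}
where $\mathcal R:=F(z,v)+3(v^2-u_*^2)y+3(v-u_*)y^2$ and $v:=P_Nu_*$. We have $F(z_*,u_*)=0$ and $|z-z_*|\lesssim\ell^{-2+\eta}$. So, by \eqref{domconv}, $[\mathcal R]_{w_N}\lesssim\ell^{-2+\eta}$ for $\|y\|_{w_N}\leq1$, and the Lipschitz constant of $\mathcal R$ in $y$ is $O(\ell^{-\infty})$.

\subsection{Solution of the Range equation}

\begin{lemma}\label{range}
The equation $QF(z,u)=0$ has a solution $h=h(\xi,\zeta)$ which is holomorphic, is real for real arguments, and satisfies
\begin{equation}\label{hest}
\|h\|_{w_N}\leq\ell^{-\frac75},\qquad[D(z_p)h]\lesssim\ell^{-\frac75}.
\end{equation}
\end{lemma}

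\begin{proof}
By \eqref{expand} the equation reads
\begin{equation}\label{rangeeq}
Q\mathcal Lh=-Q\big(b\mathcal L\tilde\be-\zeta\Lambda(b\chi+h)+3u_*y^2+y^3+\mathcal R\big).
\end{equation}
By \eqref{p2} and \eqref{sizes}, $[u_*(b\tilde\be)^2]_{w_N}\lesssim\ell^{-3/2+2\eta}$. Using also \eqref{p1}, at $h=0$ the right hand side of \eqref{rangeeq} is $O(\ell^{-3/2+3\eta})$ in the norm $[\,\cdot\,]_{w_N}$. On the ball $\|h\|_{w_N}\leq\ell^{-7/5}$ its Lipschitz constant is $O(\ell^{-1/2+\eta})$. The inverse of $Q\mathcal LQ$ costs a factor $\ell^\eta$, and $4\eta<\frac1{10}$, so the contraction principle applies on this ball. The second bound follows from $D(z_p)h=Q\mathcal Lh-Q(Wh)$ and \eqref{rangeeq}.
\end{proof}

\subsection{Solution of the Bifurcation equation}

\begin{lemma}\label{bif}
With $h$ as in Lemma \ref{range}, the remaining equation $F(z,u)_p=0$ has a holomorphic solution $\zeta(\xi)$, $\xi\in U$, which is real for real $\xi$. The resulting map $(z,u)$ satisfies, on $I$,
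\begin{equation}\label{shape}
z'=\frac{3\xi}{2j\ell^2}(1+o(1)),\qquad u=u_*+\frac\xi j\be_p+r,\qquad\|r\|_{w_N}+\|r'\|_{w_N}\lesssim\ell^{-\frac75},
\end{equation}
and $\|r\|_1+\|r'\|_1\lesssim\ell^{-9/10}$.
\end{lemma}

\begin{proof}
We compute the $p$-th coefficient of each term in \eqref{expand}, using $|f_\nu|\leq\ell_\nu^{-1/2}[f]$.
\begin{itemize}
\item $(\zeta\Lambda y)_p=\zeta b$.
\item $(\mathcal L\,b\tilde\be)_p=b\sigma$, where $\sigma:=(\mathcal L\tilde\be)_p=O(\ell^{-1})$ is real and independent of $\xi$ and $\zeta$.
\item By symmetry and Proposition \ref{inverse}, $(\mathcal Lh)_p=\langle h,\mathcal L\be_p\rangle=-\langle D(z_p)h,\chi\rangle+O(\ell^{-\infty})$. Since $\|\chi\|_0\lesssim\ell^{-1}$, this is $O(\ell^{-12/5})$ by \eqref{hest}.
\item The time frequencies of $\tilde\be^2$ lie within $2\ell^{1/4}$ of $0$ or of $2\ell$. So only the modes of $u_*$ with $\ell_\nu\geq\ell/2$ contribute to $(u_*\tilde\be^2)_p$, which is therefore $O(\ell^{-\infty})$.
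\item $(\be_p^3)_p=\frac34j$ by \eqref{coeff}.
\item The other terms are $3u_*(2b\tilde\be h+h^2)$, $y^3-b^3\be_p^3$ and $\mathcal R$. They are $O(\ell^{-19/10})$ in the norm $[\,\cdot\,]$, so their $p$-th coefficients are $O(\ell^{-12/5})$.
\end{itemize}
After division by $b$, the equation becomes
$$
\zeta=\sigma+\frac{3\xi^2}{4j}+g(\xi,\zeta),\qquad|g|\lesssim\ell^{-\frac75},
$$
with $g$ holomorphic and real for real arguments. By Rouch\'e's theorem it has exactly one root in $|\zeta|<\ell^{-3/4}$. This root is simple, hence holomorphic in $\xi$, and it is real for real $\xi$. We have $r=b\chi+h-P_N^\perp u_*$, so Cauchy estimates give \eqref{shape}. The last bound follows because $\|\cdot\|_1\leq N^{1/2}\|\cdot\|$ on $X_N$.
\end{proof}

\begin{lemma}\label{isseed}
For $\ell$ large, the map $(z,u)$ of Lemma \ref{bif} is a seed of size $N=T\ell$.
\end{lemma}

\begin{proof}
Property (S1) follows from \eqref{small}, \eqref{domconv}, \eqref{sizes} and \eqref{hest}.

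\emph{Proof of (S2).} By \eqref{shape}, $z'\geq N^{-4}$. Let $L:=L(z,u)$ and $w\in\{1,w_N\}$. On $X_N$ the operator $L-\mathcal L=-\zeta\Lambda+3(u^2-u_*^2)$ has norm $O(\ell^{-1/2+\eta})$ from $\|\cdot\|_w$ to $[\,\cdot\,]_w$. Hence item 2 of Proposition \ref{inverse} also holds for $QLQ$. For $k\in QX_N$ we have
\begin{equation}\label{offdiag}
|(Lk)_p|=|(3u^2k)_p|\lesssim\ell^{-\frac12}\|k\| .
\end{equation}
Differentiating $P_NF(z,u)=0$ with respect to $\xi$ we find
$$
L_N(u'/z')=-\partial_{tt}u=\ell^2b\,\be_p+f_0,\qquad f_0:=-Q\partial_{tt}u,
$$
and $[f_0]_w\lesssim1+N^2\ell^{-7/5}\lesssim\ell^{3/5}$. Let $k_0:=u'/z'-(QLQ)^{-1}f_0$. Then $\|k_0\|_w\lesssim\ell^3$ and $L_Nk_0=\beta\be_p$, where by \eqref{offdiag}
$$
\beta=\ell^2b+O(\ell^{\frac1{10}+\eta})\gtrsim\ell .
$$
Given $f\in X_N$, put $k_1:=(QLQ)^{-1}Qf$. The equation $L_Nk=f$ is solved by $k=k_1+\beta^{-1}(f-Lk_1)_p\,k_0$, and $\|k\|_w\lesssim\ell^2[f]_w$. This proves (S2).

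\emph{Proof of (S3).} Let $\psi$ be as in (S3). By \eqref{shape} and Lemma \ref{product},
\begin{equation}\label{S3}
|\langle uu'\psi,\psi\rangle|\leq\frac1j|\langle u_*\be_p\psi,\psi\rangle|+\frac{4\xi}{j}+O(\ell^{-\frac75}).
\end{equation}
We claim that $\langle u_*\be_p\psi,\psi\rangle=o(1)$, uniformly in $\xi$ and $\psi$. By \eqref{p3} we may replace $\psi$ by $\Pi\psi$, with an error $O(N^{-1/3})$. If $\langle\be_\nu\be_p\Pi\psi,\Pi\psi\rangle\neq0$, then $\ell_\nu=\pm\ell\pm\ell'\pm\ell''$, where $\ell',\ell''$ are time frequencies of $\Pi\psi$. The numbers $\ell\sqrt z$, $\ell'\sqrt z$, $\ell''\sqrt z$ lie within $N^{-1/2}$ of integers, so that $\dist(\ell_\nu\sqrt z,\Z)\leq3N^{-1/2}$. Now $\sqrt z\to\omega_*$, which is irrational by (A2). For each fixed $\nu$ this inequality is therefore false when $\ell$ is large. By \eqref{p3} the remaining contribution is bounded by a constant times an arbitrarily far tail of the series $\|u_*\|_1$, and the claim follows.

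Thus $6|\langle uu'\psi,\psi\rangle|\leq(24\xi+o(1))/j$, whereas $\frac1{10}z'N^2=\frac{3T^2\xi}{20j}(1+o(1))$ is larger.
\end{proof}

\subsection{Proof of the main results}\label{sec.proofs}

\begin{proof}[Proof of Theorem \ref{tree}, item 1]
Take sites $p_n$ as in Proposition \ref{inverse}, with $\ell_n$ large and strictly increasing. We apply Theorem \ref{NM} to the seeds of Lemma \ref{isseed} and obtain curves $(z_n,u_n)$ and sets $G_n$ with $|I\setminus G_n|\leq\ell_n^{-9}$. The assertions on $z_n$ and $u_n$ follow from Lemma \ref{bif}. Since $\|\be_{p_n}\|/j_n\to0$, the strict inequalities \eqref{small} hold for large $n$. So the solutions with $\xi\in G_n$ are admissible.

The functional $\cE$ and its differential are uniformly continuous on bounded subsets of $X^1$. It is therefore enough to compute $\cE(u_*+\xi\be_{p_n}/j_n)$. In the quadratic part of \eqref{cE} the increment is $\frac12\xi^2+\xi j_n\sum_{k}(u_*)_{k,j_n}$, and the second term tends to zero. The increment of the quartic part is a polynomial in $\xi$ whose coefficients tend to zero, because $|\e_j/j|\leq1$ and $\e_j/j\to0$ in $L^2$.
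\end{proof}

\begin{proof}[Proof of Theorem \ref{tree}, item 2]
Since $z_n'>0$, after removing at most one point from $G_n$ we may assume that $z_n\neq z_*$ on $G_n$. We also note that $\|u_n-u_*\|_s\to0$ for $s<1$, and that $\|u_n-u_*\|_1\to\xi/\omega_*$, where $1/\omega_*<1.1$.

\emph{Almost every energy.} By the $C^1$ convergence of $\cE(u_n)$, the sets $\cE(u_n(I\setminus G_n))$ have summable measures. By the Borel-Cantelli lemma, almost every $E$ in the interval $\{\cE(u_*)+\xi^2/2:\xi\in I\}$ equals $\cE(u_n(\xi_n))$ with $\xi_n\in G_n$, for all large $n$. These solutions satisfy \eqref{close} for large $n$. The values $z_n(\xi_n)\neq z_*$ converge to $z_*$, so infinitely many of them are different. We conclude by exhausting $]0,\infty[$ with countably many intervals $I$.

\emph{Every energy.} Fix $E>\cE(u_*)$. Let $(z,u)\in\cT_m$ have energy defect $\Delta:=E-\cE(u)>0$. We apply item 1 at $(z,u)$ with
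$$
I=\Big[\sqrt{\tfrac74\Delta},\sqrt{\tfrac{15}8\Delta}\,\Big],\qquad\text{so that}\qquad\Delta-\frac{\xi^2}2\in\Big[\frac\Delta{16},\frac\Delta8\Big]\quad\text{for }\xi\in I .
$$
We obtain solutions $(\hat z,\hat u)\in\cT_m$ with $\hat z\neq z$, with $|\hat z-z|+\|\hat u-u\|_s$ arbitrarily small, and with
\begin{equation}\label{step}
0<E-\cE(\hat u)\leq\Delta/4,\qquad\|\hat u-u\|_1\leq2\sqrt\Delta .
\end{equation}
We use this step to attach to each finite binary word $\alpha$ a solution $(z_\alpha,u_\alpha)\in\cT_m$ and a closed interval $J_\alpha$, of length at most $2^{-|\alpha|}\epsilon$, with $z_\alpha$ in its interior. The empty word corresponds to $(z_*,u_*)$. Given $\alpha$, we choose two solutions $(z_{\alpha i},u_{\alpha i})$, $i=0,1$, which satisfy \eqref{step} relative to $(z_\alpha,u_\alpha)$. We require that $z_{\alpha0}\neq z_{\alpha1}$ lie in the interior of $J_\alpha$, and that $\|u_{\alpha i}-u_\alpha\|_s\leq2^{-|\alpha|-1}\epsilon$. We then choose disjoint intervals $J_{\alpha0},J_{\alpha1}\subset J_\alpha$.

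Let $\Delta_*:=E-\cE(u_*)$. Along any infinite word, the defect after $n$ steps is at most $4^{-n}\Delta_*$, and the next increment has norm at most $2^{1-n}\sqrt{\Delta_*}$ in $X^1$. So the solutions converge in $\R\times X^1$. By \eqref{p1} the limit solves \eqref{F}. By the continuity of $\cE$ on $X^1$ it has energy $E$, and it satisfies \eqref{close}. Different infinite words give different values of $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Given a small $E$, let $\delta:=\frac{2\sqrt{2E}}{3m}$ and consider the curve of Proposition \ref{trunk}. We have $\cE(u(\xi))=\frac12m^2\delta^2\xi^2+O(\delta^4)$ in $C^1$. This function is increasing, and it takes the value $E$ at a point $\xi_E=\frac32+O(\delta^2)$. The interval $]\xi_E-2\delta^9,\xi_E[$ meets $G$. Hence there is an admissible solution $(z_*,u_*)$ of the form \eqref{trunkexp} whose energy $E_*$ satisfies $0<E-E_*\leq C\delta^{11}<E_*^3$.

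Thus the open intervals $]E_*,E_*+E_*^3[$ associated with such solutions cover some interval $]0,E_0[$, and so do countably many of them. On each of these we apply item 2 of Theorem \ref{tree} with $\epsilon=E_*^2$. The solutions obtained satisfy $|z-z_*|\leq E^2$ and $\|u-u_*\|_1\leq4E^{3/2}$. In \eqref{trunkexp} we have $\delta\xi=\sqrt{2E}/m+O(E^{3/2})$, so \eqref{expansion} follows, with $\omega=\sqrt z$. Finally $u_{1,m}\neq0$, and therefore the minimal period of $\phi$ is $2\pi/\omega$.
\end{proof}

\section{Invertibility of the Linearized Operator}\label{sec.inv}

In this section we prove Proposition \ref{inverse}. We write $d_\nu(z):=D_\nu(z)+M$, so that $d_p(z_p)=0$. By (A3) there is $\ell_0$ such that
\begin{equation}\label{mel}
|d_\nu(z_*)|\geq\ell_\nu^{-\eta}\qquad\text{whenever }\ell_\nu\geq\ell_0 .
\end{equation}

\subsection{Choice of the resonant site}

\begin{lemma}[Analysis of small divisors]\label{divisors}
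There are $c>0$ and sites $p=(\ell,j)$ with arbitrarily large $\ell$ such that $|z_p-z_*|\leq\ell^{-2+\eta}$ and
\begin{equation}\label{margin}
|d_\nu(z_p)|\geq c\,\ell_\nu^{-\eta}\qquad\text{for all }\nu\neq p\text{ with }\ell_0\leq\ell_\nu\leq T\ell .
\end{equation}
\end{lemma}

\begin{proof}
We first show that $d_\nu(z_*)$ is bounded along a sequence of sites with $\ell_\nu\to\infty$. Let $P/q$ be a convergent of the irrational number $\omega_*$. When $q\leq n<2q$, the numbers $nP/q$ run through all the multiples of $1/q$ modulo $1$, and $|n\omega_*-nP/q|\leq2/q$. Hence $|n\omega_*-k+\frac12(\omega_*-m)|\leq3/q$ for some such $n$ and some integer $k$. For $q$ large, $\nu=(2n+1,m+2k)$ is a site with $|j_\nu-\omega_*\ell_\nu|\leq6/q$, and so $|d_\nu(z_*)|\leq C$.

Let $a_\nu:=|d_\nu(z_*)|\ell_\nu^{-\eta}$. By \eqref{mel} these numbers are positive for $\ell_\nu\geq\ell_0$, and we have just seen that their infimum is zero. Let $p$ minimize $a_\nu$ among the sites with $\ell_0\leq\ell_\nu\leq H$. As $H\to\infty$ we have $a_p\to0$ and $\ell\to\infty$. In particular $|z_p-z_*|=a_p\ell^{-2+\eta}\leq\ell^{-2+\eta}$, and $j\geq\ell/2$. To prove \eqref{margin} we distinguish three cases. In the last two we use the identity
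\begin{equation}\label{det}
\ell^2d_\nu(z_p)=(\ell j_\nu-\ell_\nu j)(\ell j_\nu+\ell_\nu j)+M(\ell^2-\ell_\nu^2).
\end{equation}

\noindent{\sc First case:} $\ell_0\leq\ell_\nu\leq\ell/2$. Since $a_p\leq a_\nu$,
$$
|d_\nu(z_p)-d_\nu(z_*)|=a_p\ell^{-2+\eta}\ell_\nu^2\leq(\ell_\nu/\ell)^{2-\eta}|d_\nu(z_*)|\leq\tfrac12|d_\nu(z_*)| ,
$$
and \eqref{margin} follows from \eqref{mel}.

\smallskip\noindent{\sc Second case:} $\ell/2<\ell_\nu\leq T\ell$ and $\ell j_\nu\neq\ell_\nu j$. The first term in \eqref{det} has modulus at least $\ell_\nu j\geq\ell\ell_\nu/2$. By \eqref{Msmall} the second one has modulus at most $MT\ell\ell_\nu\leq\ell\ell_\nu/4$. Hence $|d_\nu(z_p)|\geq1/8$.

\smallskip\noindent{\sc Third case:} $\ell/2<\ell_\nu\leq T\ell$ and $\ell j_\nu=\ell_\nu j$. Then $q:=|\ell_\nu-\ell|\neq0$, and $qj/\ell=|j_\nu-j|$ is an integer. By (A2),
$$
\gamma q^{-1-\eta}\leq q\,|\omega_*-j/\ell|\lesssim q\,\ell^{-2+\eta},
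$$
so that $q\gtrsim\ell^{1-\eta}$. By \eqref{det}, $|d_\nu(z_p)|\geq Mq/\ell\gtrsim\ell^{-\eta}$. Here we used that $M>0$.
\end{proof}

\subsection{Inversion of $Q\mathcal LQ$}

Let $p$ be as in Lemma \ref{divisors}, with $\ell$ large, and let $w\in\{1,w_N\}$. From now on ``singular'' means singular for $z_p$. By Lemma \ref{nonsing}, a singular site satisfies $[\be_\nu]_w=\|\be_\nu\|_w$.

\begin{lemma}[Correctors]\label{corr}
There is $\ell_1$, independent of $p$, with the following property. For each singular site $\nu$ with $\ell_1\leq\ell_\nu\leq N$ there is a real finite sum $\chi_\nu$, supported on sites $\nu'\neq\nu$ with $|\ell_{\nu'}-\ell_\nu|+|j_{\nu'}-j_\nu|\leq\ell_\nu^{1/4}$, such that
$$
\|\chi_\nu\|_w\lesssim\ell_\nu^{-1}\|\be_\nu\|_w,\qquad
\big[\mathcal L\be_\nu-d_\nu(z_p)\be_\nu+D(z_p)\chi_\nu\big]_w=O(\ell_\nu^{-\infty})\|\be_\nu\|_w .
$$
\end{lemma}

\begin{proof}
The function $W$ is smooth and $2\pi$-periodic in $(t,x)$, and even in each variable. Let $\hat W_\kappa$, $\kappa=(\kappa_1,\kappa_2)\in\Z^2$, be its Fourier coefficients. They vanish unless $\kappa_1$ and $\kappa_2$ are even, they decay faster than any power of $|\kappa|:=|\kappa_1|+|\kappa_2|$, and $\hat W_0=M$. Since $\be_\nu\sin x=\cos(\ell_\nu t)\sin(j_\nu x)$, we have
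$$
W\be_\nu=\sum_\kappa\hat W_\kappa\,\be_{\nu+\kappa},
$$
where the formula defining $\be_\nu$ is used for all integer indices. By the properties of $w_N$, $\|\be_{\nu+\kappa}\|_w\lesssim|\kappa|^{A+1}\|\be_\nu\|_w$ for $\kappa\neq0$.

Let $\omega_p:=\sqrt{z_p}$ and $0<|\kappa|\leq\ell_\nu^{1/4}$. We have $|j_\nu-\omega_p\ell_\nu|\lesssim\ell_\nu^{-1}$ and $|\kappa_1||\omega_p-\omega_*|\lesssim\ell_\nu^{-1}$. On the other hand $|\kappa_2-\omega_*\kappa_1|\gtrsim|\kappa|^{-2}\geq\ell_\nu^{-1/2}$ by (A2). For $\ell_1$ large it follows that $|D_{\nu+\kappa}(z_p)|\gtrsim\ell_\nu|\kappa|^{-2}$. We define
$$
\chi_\nu:=-\sum_{0<|\kappa|\leq\ell_\nu^{1/4}}\frac{\hat W_\kappa}{D_{\nu+\kappa}(z_p)}\,\be_{\nu+\kappa}.
$$
The function in the second estimate is then $\sum_{|\kappa|>\ell_\nu^{1/4}}\hat W_\kappa\be_{\nu+\kappa}$. Both estimates follow from the rapid decay of $\hat W_\kappa$.
\end{proof}

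\begin{proof}[Proof of Proposition \ref{inverse}]
Item 1 is part of Lemma \ref{divisors}. The site $p$ is singular, because $D_p(z_p)=-M$. Since $d_p(z_p)=0$, item 3 holds with $\chi:=\chi_p$.

To prove item 2 we construct an approximate right inverse $\mathcal G$ of $Q\mathcal L$ on $QX_N$. We split $f\in QX_N$ as $f=f^{\rm ns}+\sum_{\nu\text{ singular}}f_\nu\be_\nu$. There is at most one singular site for each time frequency, so
\begin{equation}\label{split}
[f^{\rm ns}]_w\leq[f]_w,\qquad\sum_{\nu\text{ singular}}|f_\nu|\,[\be_\nu]_w\leq[f]_w .
\end{equation}

\emph{Non-singular sites.} We set $\mathcal Gf^{\rm ns}:=D(z_p)^{-1}f^{\rm ns}$. By \eqref{domconv}, $\|u_*\|_w\leq2\rho$. So \eqref{p1} and Lemma \ref{nonsing} give
$$
[Q\mathcal L\mathcal Gf^{\rm ns}-f^{\rm ns}]_w\leq C\rho^2[f^{\rm ns}]_w\leq\tfrac14[f^{\rm ns}]_w .
$$

\emph{High singular sites.} Let $\nu\neq p$ be singular, with $\ell_\nu\geq\ell_2$, where $\ell_2\geq\max\{\ell_0,\ell_1\}$. We set $\mathcal G\be_\nu:=d_\nu(z_p)^{-1}(\be_\nu+Q\chi_\nu)$. Since $Q$ commutes with $D(z_p)$,
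$$
d_\nu(z_p)\,(Q\mathcal L\mathcal G\be_\nu-\be_\nu)=Q\big(\mathcal L\be_\nu-d_\nu(z_p)\be_\nu+D(z_p)\chi_\nu\big)+Q(WQ\chi_\nu).
$$
By Lemma \ref{corr} and \eqref{margin} we get $[Q\mathcal L\mathcal G\be_\nu-\be_\nu]_w\lesssim\ell_\nu^{\eta-1}[\be_\nu]_w$. We fix $\ell_2$, independent of $p$, so large that this error is at most $\frac14[\be_\nu]_w$. Moreover $\|\mathcal G\be_\nu\|_w\lesssim\ell^\eta[\be_\nu]_w$.

\emph{Low singular sites.} These belong to the finite set $\{|\nu|<\ell_2\}$. For each $\nu$ in this set, (A1) provides a finite sum $k_\nu$, independent of $p$, with $[L(z_*,u_*)k_\nu-\be_\nu]<\frac18$. For $\ell$ large $k_\nu\in QX_N$, and we set $\mathcal G\be_\nu:=k_\nu$ if $\nu$ is singular. The coefficients of $L(z_*,u_*)k_\nu$ decay rapidly, and $z_p\to z_*$. By dominated convergence, $[Q\mathcal Lk_\nu-\be_\nu]_w\leq\frac14\leq\frac14[\be_\nu]_w$ for $\ell$ large, and $\|k_\nu\|_w\lesssim1$.

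\smallskip
By \eqref{split} we conclude that
$$
[Q\mathcal L\mathcal Gf-f]_w\leq\tfrac12[f]_w,\qquad\|\mathcal Gf\|_w\lesssim\ell^\eta[f]_w .
$$
Hence $Q\mathcal L\mathcal G$ is invertible by Neumann series, and $\mathcal G(Q\mathcal L\mathcal G)^{-1}$ is a right inverse of $Q\mathcal LQ$ with the required bound. It is the inverse, because $QX_N$ is finite dimensional.
\end{proof}

\end{document}
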